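\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{Singularities of collapsed Einstein four-manifolds}
\author{Claude}
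\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

A gravitational instanton, in the wide sense, is a complete noncompact Ricci-flat 4-manifold with square integrable curvature. Such spaces appear as bubbles when Einstein 4-manifolds degenerate, and much is now known about their geometry at infinity. After the work of Bando, Kasue and Nakajima \cite{BKN} and of Minerbe \cite{Minerbe}, Chen and Chen \cite{ChenChen} proved that a hyperk\"ahler instanton with faster than quadratic curvature decay is ALE, ALF, ALG or ALH. Sun and Zhang \cite{SunZhang} removed the decay assumption, which adds the types ALG$^*$ and ALH$^*$. Very recently, Li and Zhang \cite{LiZhang} classified the asymptotic cones without any holonomy assumption, and Ozuch \cite{Ozuch} showed that finite energy is equivalent to a finite second Betti number.

This paper is about the other half of a degeneration, namely the limit space to which the instantons are attached. We consider complete connected oriented 4-manifolds $(M_i,g_i,p_i)$ with
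\begin{equation}\label{eq:hyp}
\Ric_{g_i}=\Lambda_ig_i,\qquad|\Lambda_i|\le3,\qquad\int_{M_i}|\Rm|^2\le E.
\end{equation}
For closed manifolds the last condition is just a bound on the Euler characteristic. We make no assumption on the volume. Along a subsequence, $\Lambda_i\to\Lambda$, and the $M_i$ with their normalized volumes converge in the pointed measured Gromov--Hausdorff sense to a space $(X,\nu)$. If $X$ is not a point, we call it an \emph{Einstein limit}. There are two basic questions:
\begin{enumerate}
\item What does $X$ look like at the points where curvature concentrates?
\item Which spaces $X$ can occur, especially as limits of closed Ricci-flat manifolds?
\end{enumerate}

If the volume does not collapse, $X$ is an Einstein orbifold by the theorem of Anderson, Bando--Kasue--Nakajima and Tian \cite{Anderson} \cite{BKN} \cite{Tian}. In the collapsed case, Cheeger and Tian \cite{CheegerTian} proved that the curvature stays bounded away from a finite set $S\subset X$, and Naber and Tian \cite{NaberTian} deduced that $X$ is an orbifold away from finitely many points. The structure of $X$ at these points has remained open. The difficulty is that volume comparison no longer produces cones. Indeed, tangent cones of general collapsed Ricci limits need not be unique or conical, and they can have smaller dimension than the space \cite{CheegerColding}. Sun and Zhang \cite{SunZhang} solved the problem for hyperk\"ahler metrics, using the affine and holomorphic structures which $X\setminus S$ then inherits. We solve it for all Einstein metrics.

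\begin{theorem}\label{main1}
(Main Theorem 1) Let $X$ be an Einstein limit and $q\in X$. The tangent cone at $q$ is unique as a metric measure space, and it is a flat cone of the same dimension as $X$. Moreover, $t^{-m}\nu(B_t(q))$ has a finite positive limit as $t\to0$, where the cone and the exponent $m$ are in the following list.
\begin{center}
\begin{tabular}{c|l|c}
$\dim X$ & tangent cone & $m$\\\hline
$4$ & $\R^4/\Gamma$, $\Gamma$ finite & $4$\\
$3$ & $\R^3/\Gamma$, $\Gamma$ finite & $3$\\
$2$ & cone of angle $2\pi\beta$ or sector of angle $\pi\beta$, $0<\beta\le1$ & $2$\\
$2$ & sector of angle $\pi$ or $\pi/2$ & $3$\\
$2$ & sector of angle $\pi/2$ or $\pi/4$ & $4$\\
$1$ & line & $1$\\
$1$ & half line & $1$, $4/3$ or $2$
\end{tabular}
\end{center}
\end{theorem}

The exponents $4,3,2,4/3,1$ are the volume growth rates of the hyperk\"ahler gravitational instantons, and blowing those down shows that every exponent occurs. Theorem \ref{main1} comes from a finer statement. Away from $S$, the space $X$ is locally the quotient of a smooth Einstein 4-manifold, its \emph{local cover}, by isometries. We call a point of $S$ \emph{removable} if the same is true there.

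\begin{theorem}\label{main2}
(Main Theorem 2) Let $X$ be an Einstein limit.

(1) If $\dim X=3$, every point of $S$ is removable. The whole of $X$ is a smooth Riemannian orbifold, and $\nu$ has a smooth positive density.

(2) If $\dim X=2$, every point of $S$ is removable or is a Kodaira point. At a Kodaira point the metric is asymptotic to a multiple of $|z|^{2\beta-2}|\dd z|^2$ or of $|z|^{2\beta-2}\log(1/|z|)|\dd z|^2$, possibly divided by a reflection.

In particular, every Einstein limit is a topological orbifold.
\end{theorem}

See Definition \ref{def:kodaira} and Theorems \ref{thm:dim3}, \ref{thm:axis} and \ref{thm:kodaira} for details.

For the second question, Sun and Zhang \cite{SunZhang} proved that a collapsed limit of unit diameter hyperk\"ahler K3 surfaces is a flat $\mathbb T^3/\Z_2$, a singular special K\"ahler sphere, or an interval. Without special holonomy, Lott \cite{Lott} obtained results of this kind under additional assumptions on the limit. Theorem \ref{main2} lets us dispense with such assumptions.

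\begin{theorem}\label{main3}
(Main Theorem 3) Let $X$ be an Einstein limit.

(1) Suppose that $\dim X=3$, and that $X$ is compact or $\Lambda\ge0$. Then $\Lambda=0$ and the local covers are flat. If $X$ is compact, it is a flat orbifold and $\nu$ is a multiple of its volume.

(2) Suppose that $\dim X=2$, $X$ is compact and $\Lambda\le0$. Then $\Lambda=0$, the local covers are semi-flat hyperk\"ahler, $X\setminus S$ is locally special K\"ahler, and $\nu$ is a multiple of the area.
\end{theorem}

Thus closed Ricci-flat 4-manifolds of unit diameter and bounded Euler characteristic can collapse only to a flat 3-orbifold, a singular special K\"ahler surface, an interval or a circle, whatever their holonomy. Also, manifolds with $\Ric=3g$ and bounded Euler characteristic never collapse to dimension three. The theorem restricts the bubbles as well. In a collapse to dimension three, all of them have cones of ALE or ALF type.

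\begin{corollary}\label{cor:bubbles}
Suppose that $\dim X=3$, $x_i\to q\in X$ and $t_i\to0$. Then any limit of $(M_i,t_i^{-2}g_i,x_i)$ is either a finite quotient of $\R^3$, or a Ricci-flat 4-orbifold whose asymptotic cones are finite quotients of $\R^4$ or $\R^3$.
\end{corollary}

We do not claim that the $M_i$ in Theorem \ref{main3} have special holonomy. We also do not determine which angles $\beta$ occur, or which surfaces occur when $\Lambda>0$. The theorem of Li and Zhang concerns the infinity of a single manifold, and we neither use it nor reprove it. They announce a sequel on asymptotic models and applications to Einstein manifolds, which we have not seen.

Our main tool is an equation for a Killing field $K$. The self-dual and anti-self-dual parts of $\nabla K$ satisfy linear elliptic equations with no zeroth order term. Each gives a monotone, scale invariant flux, which takes the place of volume comparison. Either flux alone behaves badly if $X$ collapses further near a singular point, but the bad terms cancel in the sum. This bounds $\nabla K$ before anything is known about the tangent cones.

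Several ingredients have precedents. Divergence identities for $|\dd K^\pm|$ go back to the Israel--Robinson proofs of black hole uniqueness; see \cite{AADNS} for the Riemannian version. The signature formula for circle actions was applied to instantons in \cite{GibbonsHawking}, and Ozuch \cite{Ozuch} bounds eta invariants by the energy in a way related to our Lemma \ref{lem:flux0}. The torus reduction is the one in \cite{Lott}, and the Gauss--Bonnet formula for the conformal metric of Section 4.4 is used at infinity in \cite{LiZhang}.

\section{Notations and definitions}

We first collect the known facts that we use. We pass to subsequences freely.

\begin{notation}
$q$ is a fixed point of $X$, $r$ is the distance to $q$, and $\Omega_t=\{t/2<r<4t\}$. We put $\chi_t=\chi(r/t)$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Hausdorff measure is $\cH^d$, and $\Delta=-\nabla^*\nabla$. The constants $c,C>0$ may change from line to line.
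\end{notation}

\noindent\textbf{(A) Curvature.} By \cite[Theorem 0.8]{CheegerTian}, there are universal $\epsilon,C$ such that $\int_{B_t(x)}|\Rm|^2\le\epsilon$ and $t\le1$ imply $|\Rm|\le Ct^{-2}$ on $B_{t/2}(x)\subset M_i$. Let $S$ be the finite set of atoms of mass at least $\epsilon$ of the limit of $|\Rm|^2\dd\mathrm{Vol}$, and let $X^*=X\setminus S$. The curvature of $M_i$ is locally uniformly bounded over $X^*$, and near $q\in S$ the bound is $Cr^{-2}$. If $\Lambda=0$, the same bound holds near infinity.

\medskip\noindent\textbf{(B) Local covers} (\cite{Fukaya87} \cite{Fukaya88} \cite{CFG}; see also \cite{Lott} and \cite[Section 2]{SunZhang}). Each $x\in X^*$ has a neighborhood $\tilde U/\cG$. Here $\tilde U$ is a ball in a smooth oriented 4-manifold with $\Ric=\Lambda g$, obtained as a limit of balls in tangent spaces of $M_i$. Near $q$ it has radius $cr$ and bounded geometry at that scale. The pseudogroup $\cG$ consists of orientation preserving isometries. Its Lie algebra $\n$ is nilpotent of dimension $4-d$, where $d=\dim X$, and these algebras form a locally constant sheaf of Killing fields. If $d<4$, every orbit has positive dimension.

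We regard invariant tensors on the local covers as objects on $X^*$. We have $\nu=\rho\,\cH^d$ with $\rho=|K_1\wedge\dots\wedge K_{4-d}|$ for suitably normalized bases of $\n$, and $\int\dv Z\,\dd\nu=0$ for every compactly supported invariant vector field $Z$. Since $\tilde U/\cG$ has curvature at least $-Cr^{-2}$ in the sense of Alexandrov,
\begin{equation}\label{eq:area}
\cH^d(\Omega_t)\le Ct^d.
\end{equation}
Counting preimages in $M_i$ gives, for invariant $\phi\ge0$ and $\delta\le cr(x)$,
\begin{equation}\label{eq:cover}
\int_{B_\delta(x)}\phi\,\dd\nu\le C\delta^{-4}\nu(B_\delta(x))\int_{B_{2\delta}(\tilde x)}\phi\,\dd\mathrm{Vol}.
\end{equation}

\medskip\noindent\textbf{(C) Fibrations} (\cite{Fukaya88} \cite{CFG}). Over a compact subset of $X^*$, the manifold $M_i$ has a singular fibration by small infranilmanifolds. It also has an invariant metric whose difference from $g_i$ tends to zero smoothly. Near a given point, $\cG$ is the limit of the fundamental groups of the fibers over it.

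If $d=3$, this is a Seifert fibration over an orbifold whose local groups are cyclic groups of rotations. If $d=2$, the fibers are circles, tori or Klein bottles. In the first two cases $\cG$ is abelian, so it acts trivially on $\n$ and preserves the orientation of the base. Hence $X^*$ is a surface with isolated orbifold points, and its boundary is the disjoint union of two closed sets. Over an \emph{axis} the fibers are circles and one element of $\n$ vanishes. Over a \emph{mirror} the fibers are Klein bottles and $\cG$ acts on $\n$ by a reflection. The monodromy of $\n$ along a loop is a limit of conjugates of integer matrices, so it has integer trace.

\medskip\noindent\textbf{(D) The lower Ricci bound.} The Bishop--Gromov and Laplacian comparison theorems of dimension four hold on $X$ \cite{CheegerColding}. Geodesics in a Ricci limit space do not branch \cite{Deng}. So for $x\ne q$, the points that can be reached from $x$ by a shortest path through $q$ lie on a single geodesic. If $d\ge2$, it follows that removing finitely many points does not change the length metric, and that small punctured balls are connected and have one end at the center.

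\medskip\noindent\textbf{(E) Rescaling.} A tangent cone $(Y,o)$ at $q$, taken along $t_j\to0$, is an Einstein limit with $\Lambda=0$ and $S\subset\{o\}$. We write $Y^*=Y\setminus\{o\}$. The local covers converge smoothly, and normalized elements of $\n$ subconverge to elements of $\n_Y$, so $\dim Y\le d$. If $\dim Y<d$, then $t_j^{-d}\cH^d(\Omega_{t_j})\to0$. If $\dim Y=d$, the convergence is smooth and preserves orbit types on compact subsets of $Y^*$, because the limit frame bundles are then equivariantly diffeomorphic \cite{Fukaya88}. When $\Lambda=0$, the same holds for $t_j\to\infty$.

\medskip
When $d=2$, we write the Gram matrix of a normalized basis of $\n$ as
$$G=\frac{\rho}{\operatorname{Im}\tau}\begin{pmatrix}1&\operatorname{Re}\tau\\\operatorname{Re}\tau&|\tau|^2\end{pmatrix}.$$
This defines a multivalued map $\tau$ to the hyperbolic upper half plane $(\mathbb H,g_{\mathbb H})$.

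\begin{example}
If $\tau(\zeta)$ is holomorphic and $\rho$ is constant, then $\operatorname{Im}\tau\,|\dd\zeta|^2+G_{ab}\dd x^a\dd x^b$ is hyperk\"ahler. It is called \emph{semi-flat}, and its base $\operatorname{Im}\tau\,|\dd\zeta|^2$ is called \emph{special K\"ahler}.
\end{example}

\begin{definition}\label{def:kodaira}
Let $d=2$. A point $q$ is a \emph{Kodaira point} if a punctured neighborhood, or its double along two mirrors, is a punctured disc with a coordinate $z$ such that
$$\rho=\rho_0+O(|z|^\sigma),\qquad g_X=C(1+O(|z|^\sigma))\operatorname{Im}\tau\,|z|^{2\beta-2}|\dd z|^2,$$
where $\rho_0,\sigma>0$ and $0<\beta\le1$, and one of the following holds:
\begin{enumerate}
\item the monodromy has order $1,2,3,4$ or $6$, and $\tau=\tau_0+O(|z|^\sigma)$ with $\tau_0\in\mathbb H$;
\item the monodromy is parabolic, and $\tau=\tau_0-ia\log z+O(|z|^\sigma)$ with $a>0$.
\end{enumerate}
\end{definition}

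These are the two kinds of monodromy of the singular fibers of an elliptic surface.

\section{Collapse along a Killing field}

In this section we prove the first part of Main Theorem 2. In the first two subsections we derive the equation for $\nabla K$ and estimate its flux. In the third we bound $\nabla K$ near a singular point. The length of $K$ then has a limit, and the fourth subsection treats the two cases where this limit is zero or positive. In the last two subsections we exclude the first case in dimension three and finish the proof. The first four subsections will be used again in dimension two.

\subsection{The equation for $\nabla K$}

Let $K$ be a Killing field without zeros on an oriented 4-manifold with $\Ric=\Lambda g$. Put $u=|K|$ and $\lambda=u^2$. Split the skew endomorphism $A=\nabla K$ into its self-dual and anti-self-dual parts $A_\pm$, and define $f_\pm\ge0$ by $A_\pm^2=-f_\pm^2\,\mathrm{Id}$. We normalize norms so that $|A_\pm|=f_\pm$. The singular values of $A$ are $f_++f_-$ and $b=|f_+-f_-|$. Define
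$$Z_\pm=-2A_\pm K,\qquad J=\lambda^{-2}(Z_+-Z_-),\qquad\cL_\pm=\Delta-2\lambda^{-1}\nabla_{Z_\pm}.$$
Then $\nabla\lambda=Z_++Z_-$, and $J^\flat=\pm*(\theta\wedge\dd\theta)$ for $\theta=K^\flat/\lambda$.

Let $I_1,I_2,I_3$ be an orthonormal frame of self-dual complex structures. Since the metric is Einstein, the self-dual part of the curvature has the form
$$R(V,W)_+=\sum w_{jk}\langle I_jV,W\rangle I_k.$$
The matrix $w_+=(w_{jk})$ is symmetric with trace $-\Lambda/2$. Define $w_-$ in the same way. The metric is flat exactly when $w_+=w_-=0$.

\begin{lemma}\label{lem:identity}
We have $|\nabla A_\pm|^2=\lambda|w_\pm|^2$, $\cL_\pm A_\pm=0$ and $\dv J=0$. For every function $\psi$,
\begin{equation}\label{eq:div}
\lambda^{-1}\cL_\pm\psi=\dv(\lambda^{-1}\nabla\psi\mp\psi J).
\end{equation}
Where $f_\pm>0$, put $e_\pm=A_\pm/f_\pm$. Then
\begin{equation}\label{eq:Q}
\lambda^{-1}\cL_\pm f_\pm=Q_\pm:=\frac{|w_\pm|^2-|w_\pm e_\pm|^2}{f_\pm}\ge0,
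\end{equation}
and $Q_\pm\ge|w_\pm|^2/(3f_\pm)$ if $\Lambda=0$. Finally,
\begin{equation}\label{eq:loglambda}
\Delta\log\lambda=\lambda^2|J|^2-2\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Take the frame parallel at a point and write $A_+=\sum a_kI_k$. The Killing identity $\nabla_VA=R(V,K)$ gives
$$\nabla_Va_k=\sum_jw_{jk}\langle I_jV,K\rangle.$$
The vectors $I_jK$ are orthogonal of length $u$. Hence $|\nabla A_+|^2=\lambda|w_+|^2$ and $|\nabla f_+|^2=\lambda|w_+e_+|^2$. Since $\langle I_jZ_+,K\rangle=2\lambda a_j$, we also get $\nabla_{Z_+}a=2\lambda w_+a$. The curvature tensor is divergence free, so in an orthonormal frame $E_l$,
$$\Delta A_+=\sum_lR(E_l,AE_l)_+=4\sum w_{jk}a_jI_k.$$
Thus $\cL_+A_+=0$. It follows that $f_+\cL_+f_+=|\nabla A_+|^2-|\nabla f_+|^2$, which is (\ref{eq:Q}). A trace-free symmetric $3\times3$ matrix satisfies $|we|^2\le\frac23|w|^2$ for unit $e$. Reversing the orientation gives the same statements for $A_-$.

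Next, $|Z_\pm|^2=4\lambda f_\pm^2$ and $\dv Z_\pm=8f_\pm^2+2\lambda\tr w_\pm=8f_\pm^2-\Lambda\lambda$. Therefore
$$\dv J=8\lambda^{-2}(f_+^2-f_-^2)-2\lambda^{-3}(|Z_+|^2-|Z_-|^2)=0,$$
and (\ref{eq:div}) follows by expanding its right side. The same formulas give
$$\lambda^2(\Delta\log\lambda+2\Lambda)=2|Z_+|^2+2|Z_-|^2-|Z_++Z_-|^2=|Z_+-Z_-|^2.\qedhere$$
\end{proof}

We set $Q_\pm=0$ where $f_\pm=0$. Suppose that $\Lambda=0$ and $Q_\pm\equiv0$ on a connected manifold. Then $w_\pm=0$ and $\nabla f_\pm=0$ wherever $f_\pm>0$, so $f_\pm$ is constant. Whether or not this constant is zero, $A_\pm$ is parallel and $w_\pm\equiv0$.

\subsection{Killing fields that almost vanish}

The field $J$ is large where $K$ is close to a rotation about a surface. The next lemma shows that the factor $b$ compensates for this.

\begin{lemma}\label{lem:almost}
Let $K$ be a Killing field without zeros on a ball $B_4\subset\R^4$ whose metric is $C^2$-close to the Euclidean one. Then
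$$\int_{B_2}b|J|\le C\big(\sup_{B_2}u\big)^{-1},$$
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
We first show that $b\le Cu$ on $B_3$. Suppose that $b_0\ge Nu_0$ at some point, with $N$ large, and follow the curve $\dot x=-A^{-1}K$ from there. Along it $u=u_0e^{-t}$. As long as $b\ge b_0/2$, its speed is at most $2u/b_0$, so its length is at most $2/N$. Since $|\nabla b|\le Cu$, the total change of $b$ is at most $Cu_0^2/b_0<b_0/2$. So the curve exists for all time and converges to a zero of $K$, a contradiction.

Now normalize $\sup_{B_3}(u+|A|)=1$. By the Killing identity and Gronwall's inequality, $u+|A|\ge c$ on $B_3$. Since $|J|\le Cu^{-3}$, we have to bound $\int bu^{-3}$. Fix a small $\delta>0$. It suffices to bound the integral over the $\delta$-neighborhood of a point $x$ with $u(x)\le\delta$. At such a point $A(x)$ has a singular value at least $c$ on some 2-plane. Foliate the neighborhood by closed coordinate discs parallel to this plane. On each disc, $|K(y)-K(y')|\ge c|y-y'|$.

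Let $y_0$ be a minimum point of $u$ on the disc, and put $\varepsilon=u(y_0)$ and $s=|y-y_0|$. Then $c(\varepsilon+s)\le u\le C(\varepsilon+s)$. From $b(y_0)\le C\varepsilon$ and $|\nabla b|\le Cu$ we get $b\le C(\varepsilon+s^2)$. So the integral over the disc is at most
$$C\int_0^1\frac{\varepsilon+s^2}{(\varepsilon+s)^3}\,s\,\dd s\le C.\qedhere$$
\end{proof}

Now let $K$ be a section of $\n$ without zeros over a punctured ball around $q$. We allow $K$ to be defined only up to sign, since $u$, $f_\pm$ and $J$ do not see the sign. Put
$$v(t)=t^{-3}\int_{\Omega_t}u^{-1}\dd\nu.$$
We have $\lambda^{-1}|\nabla A_\pm|\le Cr^{-2}u^{-1}$. Cover $\{t\le r\le2t\}$ by a bounded number of balls of radius $ct$, and apply (\ref{eq:cover}) and Lemma \ref{lem:almost} on each of them. This gives
\begin{equation}\label{eq:fluxbound}
\int\Big(\lambda^{-1}(|\nabla A_+|+|\nabla A_-|)+b|J|\Big)|\nabla\chi_t|\,\dd\nu\le Cv(t).
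\end{equation}
Since $\dv J=0$, the number
$$\mathfrak e=\int\langle J,\nabla\chi_t\rangle\,\dd\nu$$
does not depend on $t$ for small $t$. We call it the \emph{Euler flux} at $q$.

\subsection{Boundedness of $\nabla K$}

\begin{proposition}\label{prop:bounded}
Let $d\in\{2,3\}$ and let $K$ be as above. Assume that

(a) $v(t)$ is bounded as $t\to0$;

(b) if $Y$ is a tangent cone along $t_j$ and $\inf v(t_j)>0$, then $\dim Y\ge2$, and constant multiples of $K$ subconverge on $Y^*$ to a Killing field without zeros.

Then $\nabla K$ is bounded near $q$, and $u$ extends to a Lipschitz function near $q$.
\end{proposition}

\begin{proof}
Fix a small $r_0$ and choose $L>0$ with $f_\pm\le L$ on $\{r_0/2\le r\le r_0\}$. Let $\Psi$ be smooth and convex, zero exactly on $[0,L]$, with $\Psi'=1$ on $[2L,\infty)$. Put $\psi_\pm=\Psi(f_\pm)$ and
\begin{equation}\label{eq:Xi}
\Xi=\lambda^{-1}\nabla(\psi_++\psi_-)-(\psi_+-\psi_-)J.
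\end{equation}
By Lemma \ref{lem:identity}, $\dv\Xi$ is the sum of the two nonnegative functions $\lambda^{-1}\cL_\pm\psi_\pm\ge\Psi'(f_\pm)Q_\pm$. Since $\Xi$ vanishes near $\{r=r_0\}$,
$$\mathcal M(t):=\int_{B_{r_0}(q)}\chi_t\dv\Xi\,\dd\nu=-\int\langle\Xi,\nabla\chi_t\rangle\,\dd\nu.$$
This quantity is nonnegative and increases as $t$ decreases. Because $|\psi_+-\psi_-|\le b$, (\ref{eq:fluxbound}) gives $\mathcal M(t)\le Cv(t)$. In particular $\dv\Xi$ is integrable.

Suppose that $\mathcal M(t_j)\to0$ for some $t_j\to0$. Then $\cL_\pm\psi_\pm=0$ on the connected punctured ball. The strong maximum principle gives $\psi_\pm=0$, that is, $f_\pm\le L$. This settles the case $\liminf v=0$.

It remains to find such a sequence when $v\ge c>0$ and $\nabla K$ is unbounded. Choose $x_j$ with $t_j=r(x_j)\to0$ and $|\nabla K|(x_j)\to\infty$. Set
$$g_j=t_j^{-2}g,\qquad K_j=K/c_j,\qquad\nu_j=\nu/(c_jt_j^4),$$
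with $c_j>0$ chosen by (b) so that $K_j$ converges to a field without zeros. The endomorphism $\nabla K_j=\nabla K/c_j$ is bounded at $x_j$, so $c_j\to\infty$. If we also replace $\psi_\pm$ by $\psi_\pm/c_j$, this rescaling leaves $v$, $\mathcal M$ and the measures $Q_\pm\nu$ unchanged. Since $c\le v\le C$, the $\nu_j$ subconverge to a positive multiple of the measure of $Y$.

The Euler flux of $(g_j,K_j,\nu_j)$ is $c_j\mathfrak e$. It is bounded in $j$, so $\mathfrak e=0$.

The integral of $\dv\Xi$ over $B_{Rt_j}(q)$ tends to zero for each $R$. Where the limit of $f_\pm/c_j$ is positive, we have $\Psi'(f_\pm)=1$ for large $j$. Hence $Q_\pm=0$ in the limit, and $A_\pm$ is parallel on the connected set $Y^*$. So on the rescaled annulus, $\psi_\pm/c_j$ converges in $C^1$ to a constant. As the Euler flux is zero, we may subtract a constant from $\psi_+-\psi_-$ in (\ref{eq:Xi}) without changing $\mathcal M(t_j)$. Therefore $\mathcal M(t_j)\to0$, as required.

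Finally, $|\nabla u|\le f_++f_-$, so $u$ is Lipschitz by (D).
\end{proof}

\subsection{Volume cones and removable points}

\begin{lemma}\label{lem:cone}
Suppose that $\nu(B_t(q))\le Ct^4$. Then $t^{-4}\nu(B_t(q))$ has a positive limit. For every tangent cone $Y$, the local covers of $Y^*$ are flat and have Euclidean coordinates $x$ with $r=|x|$. In these coordinates every element of $\n_Y$ has the form $K=Ax$.
\end{lemma}

\begin{proof}
The limit exists by Bishop--Gromov, so $\nu_Y(B_t(o))=ct^4$. The nonnegative distribution $3/r-\Delta r$ on $Y^*$ therefore vanishes on all compactly supported functions of $r$, and so it is zero. Thus $r$ is smooth on the local covers, and the Bochner formula gives $\nabla^2(r^2/2)=g$. A Ricci-flat four-dimensional cone is flat. The elements of $\n_Y$ preserve $r$, so they are linear.
\end{proof}

The local quotient by $K$ is a 3-manifold $(N,g_N)$. Put $h=\lambda g_N$ and $\varpi=\lambda^2J^\flat$, which is a 1-form on $N$. The Einstein equation is equivalent to the standard reduced system
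\begin{equation}\label{eq:KK}
\begin{gathered}
\Ric_h=\frac{\dd\lambda\otimes\dd\lambda-\varpi\otimes\varpi}{2\lambda^2}+\frac{2\Lambda}{\lambda}h,\qquad
\Delta_h\log\lambda=\frac{|\varpi|_h^2}{\lambda^2}-\frac{2\Lambda}{\lambda},\\
\dd\varpi=0,\qquad\dd(\lambda^{-2}*_h\varpi)=0.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:remove}
Let $(N^*,h,\lambda,\varpi)$ solve (\ref{eq:KK}), where $N^*$ is a smooth punctured neighborhood of a point $q$ of its completion. Suppose that $\lambda^{\pm1}$, $\dd\lambda$ and $\varpi$ are bounded, and that the rescalings of $N^*$ at $q$ converge smoothly to $\R^3\setminus\{0\}$. Then the solution extends smoothly over $q$, and so does the corresponding Einstein metric on $\R\times N^*$.
\end{lemma}

\begin{proof}
By (\ref{eq:KK}), $h$ has bounded Ricci curvature, hence bounded curvature. The annuli of radius $t$ are simply connected, so they have charts in which $h$ is Euclidean up to $O(t^2)$ in the scale invariant $C^{1,\alpha}$ norm. Consecutive charts differ by a Euclidean motion, up to the same error. Patching them as in \cite[Section 5]{BKN} gives coordinates with $h_{jk}=\delta_{jk}+O(|x|^2)$ and $\partial h_{jk}=O(|x|)$.

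Now pass to harmonic coordinates, in which $h\in W^{1,p}$ for all $p$. A cutoff argument shows that (\ref{eq:KK}) holds weakly across $q$. Elliptic regularity gives $h,\lambda\in W^{2,p}$ and $\varpi\in W^{1,p}$, and then smoothness. On the ball we can write $\lambda^{-2}*_h\varpi=\pm\dd\alpha$ with $\alpha$ smooth. The extension is $\lambda(\dd t+\alpha)^2+\lambda^{-1}h$.
\end{proof}

\subsection{Vanishing of the Euler flux}

For the rest of this section $d=3$. Then $\n$ has a generator $K$ without zeros, defined up to sign, such that $\nu=u\,\cH^3$. The next lemma uses the energy bound inside the bubbles.

\begin{lemma}\label{lem:flux0}
If $d=3$, the Euler flux vanishes at every point.
\end{lemma}

\begin{proof}
Let $\Sigma\subset X^*$ be a smooth closed 2-orbifold bounding a small neighborhood of $q$. By (C), its preimage $\Sigma_i\subset M_i$ is a Seifert manifold which bounds a compact domain $W_i$ of diameter at most $1$ in $M_i$. It has bounded second fundamental form, and its volume tends to zero. Let $e_i$ be its rational Euler number. Normalize the generator of the fibers so that it converges to $K$, and let $\ell_i\to0$ be its period. Since $J^\flat=\pm*(\theta\wedge\dd\theta)$,
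$$|\mathfrak e|=\Big|\int_\Sigma\dd\theta\Big|=\lim\ell_i|e_i|.$$
So it suffices to bound $e_i$.

We first bound the signature of $W_i$. The Chern--Gauss--Bonnet formula and (\ref{eq:hyp}) bound its Euler characteristic. The Betti numbers of $\Sigma_i$ are bounded in terms of $\Sigma$, and $b_3(W_i)\le b_0(\Sigma_i)$. A class in $H^1(W_i;\R)$ which vanishes on $\Sigma_i$ extends by zero to $M_i$. Hence $b_1(W_i)$ is at most $b_1(\Sigma_i)$ plus the rank of the image of the first homology of a unit ball in $H_1(M_i;\R)$. Under a lower Ricci bound this rank is bounded \cite{KapovitchWilking}. So $b_2(W_i)$ and $\sign(W_i)$ are bounded.

Close up $W_i$ with the orbifold disc bundle $D_i$ associated with $\Sigma_i\to\Sigma$. Interpolate from $g_i$ to the invariant metric on a collar, and extend it to an invariant metric on $D_i$. The singular points of $D_i$ are isolated, and their number and orders are those of the cone points of $\Sigma$. Also $|\sign(D_i)|\le b_0(\Sigma)$. The orbifold signature theorem \cite{Kawasaki} therefore gives
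$$3\sign(W_i)=\int_{W_i}p_1+\int_{D_i}p_1+O(1).$$
The first integral is bounded by (\ref{eq:hyp}). Away from the zero section of $D_i$, the form $p_1$ is the differential of Bott's transgression form. This is a universal polynomial in $\theta$, $\dd\theta$, $\nabla K$ and the curvature, and it is even in $K$. It is bounded on $\Sigma_i$, so its integral there tends to zero. Its residue at the zero section is the self-intersection number $\pm e_i$ \cite{BaumCheeger}. Thus $\int_{D_i}p_1=\pm e_i+o(1)$, and $e_i$ is bounded.
\end{proof}

\subsection{Three-dimensional limits}

\begin{theorem}\label{thm:dim3}
If $d=3$, every $q\in S$ is removable and $u(q)>0$. In particular, $X$ is a smooth Riemannian orbifold and $u$ is smooth on $X$.
\end{theorem}

\begin{proof}
Here $v(t)=t^{-3}\cH^3(\Omega_t)$, which is bounded by (\ref{eq:area}). If $\inf v(t_j)>0$, the tangent cone has dimension three by (E). Then the limit of $K$ generates $\n_Y$ and has no zeros. So Proposition \ref{prop:bounded} applies, and $u(q)$ is defined.

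Suppose that $u(q)=0$. Then $u\le Cr$ and $\nu(B_t(q))\le Ct^4$. By Lemma \ref{lem:cone}, $\nu(\Omega_t)\ge ct^4$, so $v\ge c$. Any tangent cone $Y$ is thus three-dimensional, and on it $K=Ax$ with $f_\pm$ constant. We compute
$$\langle J,\nabla r\rangle=2(f_+^2-f_-^2)\,r\lambda^{-2}.$$
Lemma \ref{lem:flux0}, applied to $Y$, gives $f_+=f_-$. So $A$ is a rotation of one 2-plane and $A_+-A_-$ is a rotation of the orthogonal plane. Hence $J=0$, and $\log\lambda$ is harmonic on $Y^*$ by (\ref{eq:loglambda}). But $\partial_r\log\lambda=2/r$, so its flux through $\{r=t\}$ is a positive multiple of $t^2$. This is a contradiction.

Therefore $u(q)>0$. Since $\nabla K$ is bounded, so are $\dd\lambda$ and $\varpi$, and $h$ has bounded curvature near $q$ by (\ref{eq:KK}). Up to a constant factor, $h$ and $g_X$ have the same tangent cones. Let $r_h$ be the $h$-distance to $q$. Shortest paths from $q$ lie in $X^*$ after their initial point, so the Riccati inequality along them gives $\Delta_hr_h\le2/r_h+C$. Together with (\ref{eq:area}), this shows that $t^{-3}\cH^3(B_t(q))$ has a finite positive limit.

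So every tangent cone is three-dimensional, is flat away from $o$, and has constant volume ratio. As in Lemma \ref{lem:cone}, it is the cone over a connected spherical 2-orbifold. That is, it equals $\R^3/\Gamma$, where $|\Gamma|$ is determined by the volume ratio. There are finitely many such cones and the set of tangent cones is connected, so the tangent cone is unique. By (E), a punctured neighborhood of $q$ is the orbifold $(0,1)\times\mathbb S^2/\Gamma$. Its $\Gamma$-cover satisfies the hypotheses of Lemma \ref{lem:remove}. The isometric action of $\Gamma$ extends over $q$ and preserves $\lambda$ and $\varpi$, so its elements lift to isometries of the four-dimensional extension.
\end{proof}

\section{Collapse to surfaces and intervals}

In this section we finish the proofs of Main Theorems 1 and 2. In the first four subsections $d=2$. We determine the topology near a singular point and recall the reduced equations. Then we show that singular points on an axis are removable, and that all others are Kodaira points. The last subsection treats $d=1$.

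\subsection{Topology near a singular point}

\begin{lemma}\label{lem:topology}
If $d=2$, every $q\in S$ has a punctured neighborhood homeomorphic to $\mathbb S^1\times[0,\infty)$ or to $[0,1]\times[0,\infty)$. In the second case, each of the two sides is an axis or a mirror.
\end{lemma}

\begin{proof}
Call a compact curve in $X^*$ \emph{proper} if it is a simple closed curve in the interior, or a simple arc which meets $\partial X^*$ exactly in its endpoints. We claim that for small $\varepsilon$, every proper curve in $U=B_\varepsilon(q)\setminus\{q\}$ separates $U$.

If not, some proper curve has odd intersection number with a loop in $U$. Pull back its dual class by the fibration in (C). We get a nonzero class in $H^1(M_i;\Z_2)$ supported in a ball of radius $2\varepsilon$. The corresponding double cover is connected over that ball and trivial outside it. Letting $i\to\infty$ and then $\varepsilon\to0$, we obtain two copies of $X$ glued at $q$ as a Ricci limit space. Geodesics branch in this space, contrary to (D).

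By (D), $q$ is a single end of $U$. So it has arbitrarily small connected neighborhoods $N$ whose frontiers are finite unions of proper curves. Given $\varepsilon'\le\varepsilon/4$, any two points of $\{r=\varepsilon'\}$ can be joined in $U\setminus N$ if $N$ is small enough. Each frontier curve separates, so only one of them cuts off a piece which reaches $\{r=\varepsilon'\}$. Adding the other pieces to $N$, we get a nested neighborhood basis with connected frontiers $\gamma_j$.

By the claim, the compact surface between $\gamma_j$ and $\gamma_k$ is planar. At most one of its boundary circles meets $\partial X^*$, because an arc joining two different boundary circles does not separate. If $\partial X^*$ does not accumulate at $q$, these surfaces are eventually annuli. If it does, no component of $\partial X^*$ near $q$ is a circle. Then the $\gamma_j$ are eventually arcs, and the surfaces between them are discs. The last assertion follows from (C).
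\end{proof}

\subsection{The reduced equations}

Away from the axes, write the metric of a local cover as $g_X+G_{ab}\theta^a\theta^b$ with $\dd\theta^a=F^a\,\dd\mathrm{Area}$. Put $|F|^2=G_{ab}F^aF^b$, and let $\kappa$ be the Gauss curvature of $g_X$. The Einstein equation (see \cite{Lott}) says that $\rho G_{ab}F^b$ is constant and that
\begin{gather}
\rho^{-1}\dv_X(\rho\,G^{-1}\nabla G)=FF^TG-2\Lambda\,\mathrm{Id},\label{eq:vertical}\\
\kappa g_X=\nabla^2\log\rho+\tfrac12\dd\log\rho\otimes\dd\log\rho+\tfrac12\tau^*g_{\mathbb H}+(\tfrac12|F|^2+\Lambda)g_X.\label{eq:horizontal}
\end{gather}
Taking traces gives
\begin{gather}
\Delta_X\rho=(\tfrac12|F|^2-2\Lambda)\rho,\label{eq:rho}\\
\kappa-\tfrac12\Delta_X\log\rho=\tfrac14|\nabla\log\rho|^2+\tfrac14|\dd\tau|_{\mathbb H}^2+\tfrac12|F|^2+\Lambda.\label{eq:gauss}
\end{gather}
The trace-free part of (\ref{eq:vertical}) says that the tension field of $\tau$ is
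\begin{equation}\label{eq:tension}
T(\tau)=-\dd\tau(\nabla\log\rho)+O(|F|^2).
\end{equation}
The constants $\rho G_{ab}F^b$ equal $\pm*(K_1^\flat\wedge K_2^\flat\wedge\dd K_a^\flat)$. So $F=0$ on any connected region which contains an axis.

\subsection{Singular points on an axis}

\begin{theorem}\label{thm:axis}
Suppose that $d=2$ and that an axis ends at $q\in S$. Then $q$ is removable. The tangent cone is a sector of angle $\pi$ or $\pi/2$ with $m=3$, or of angle $\pi/2$ or $\pi/4$ with $m=4$.
\end{theorem}

\begin{proof}
Let $U$ be the half strip of Lemma \ref{lem:topology} if both sides are axes. Otherwise let $U$ be its double along the mirror, and double the tangent cones in the same way. By (C), $\n$ is trivial over $U$. Let $K_0,K_1\in\n$ vanish on the two sides and rotate with unit speed about them. Choose $K\in\n$ proportional to neither. If there is a mirror, we take $K$ to be an eigenvector of the reflection. This is possible because the reflection exchanges the lines of $K_0$ and $K_1$. Then $K$ has no zeros and is defined up to sign on $X^*$ near $q$.

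Let $Y$ be a tangent cone. The axis reaches every small radius, so at every distance from $o$ there is a point where a nonzero element of $\n_Y$ vanishes. In dimension one this happens only at endpoints. Hence $\dim Y=2$, the convergence is smooth, and $Y^*$ is connected. By compactness, any point of $U$ at small distance $t$ from $q$ can be joined to either axis by a path of length at most $Ct$ in $\{r\ge ct\}$. The Killing identity along this path gives
$$|K_0|+|K_1|\le Cr.$$
Now $\rho$ is a constant multiple of $|K_0\wedge K|$, and also of $|K_1\wedge K|$. So $\rho/u\le Cr$, and $v$ is bounded by (\ref{eq:area}). If the normalized limit of $K$ along $t_j$ has a zero, it is proportional to the limit of $K_0$ or $K_1$, and then $v(t_j)\to0$. Thus Proposition \ref{prop:bounded} applies.

\emph{Case 1: $u(q)=0$.} Then $\rho\le Cr^2$ and Lemma \ref{lem:cone} applies. The algebra $\n_Y$ is a maximal abelian subalgebra of $\mathfrak{so}(4)$. So the tangent cone of $U$ is the quadrant $\R^4/\mathbb T^2$, and $K_0,K_1$ are independent. By (E), $U$ has no orbifold points near $q$. Since $F=0$, the metric $g_X+G$ is defined on
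$$U\times\n/(2\pi\Z K_0+2\pi\Z K_1).$$
It closes up smoothly over the two axes and gives an Einstein metric on a punctured 4-ball, whose rescalings converge smoothly to $\R^4\setminus\{0\}$. The Chern--Gauss--Bonnet formula on annuli shows that it has finite energy. By the removable singularity theorem of \cite[Section 5]{BKN}, it extends smoothly.

\emph{Case 2: $u(q)>0$.} Since $\nabla K$ is bounded, $K$ becomes parallel in each tangent cone. The local covers are then products of a line and a Ricci-flat 3-manifold, so they are flat. The limit of $K_0$ is a unit rotation commuting with $K$. It follows that $\varrho=|K_0|$ is a multiple of $\rho$ on the tangent cone, and that $\dd\varrho$ is parallel of unit length on the flat base. So there are no orbifold points, and $\varrho$ vanishes exactly on the axes and at $o$. By completeness, the universal cover of the interior develops isometrically onto the half plane $\{\varrho>0\}$. A nontrivial deck group would make the boundary compact, whereas the axes are unbounded. Hence the tangent cone of $U$ is the half plane.

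Both $K_0$ and $K_1$ tend to zero at $q$ and $K$ does not, so $K_1$ is a multiple of $K_0$. The tangent cone shows that $K_1=\pm K_0$. Therefore $g_X+G$ on $U\times\n/2\pi\Z K_0$ closes up smoothly over both axes. Its quotient by $K$ is a punctured 3-ball whose rescalings converge to $\R^3\setminus\{0\}$. Lemma \ref{lem:remove} extends it.

In both cases the isometries generated by $\n$, and the reflection if there is one, extend to the completion. So $q$ is removable, with $m=4$ in Case 1 and $m=3$ in Case 2. A mirror halves the angle.
\end{proof}

\subsection{Kodaira points}

\begin{theorem}\label{thm:kodaira}
If $d=2$ and no axis ends at $q\in S$, then $q$ is a Kodaira point.
\end{theorem}

\begin{proof}
After doubling along the mirrors if there are any, a punctured neighborhood of $q$ is a half cylinder. At this stage it might have infinitely many orbifold points. By (\ref{eq:area}) the functions $\chi_{2^{-j}}$ have bounded Dirichlet energy, so their averages have arbitrarily small energy. The cylinder thus has infinite modulus, and we can write
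$$g_X=e^{2\psi}(\dd s^2+\dd\varphi^2),\qquad s\ge0,\quad\varphi\in\R/2\pi\Z.$$
A subscript $0$ refers to the flat metric $\dd s^2+\dd\varphi^2$. Let $P_s=[s-1,s+1]\times\mathbb S^1$. We call a quantity \emph{negligible} if it is $O(e^{-\sigma s})$ on $P_s$ for some $\sigma>0$.

\emph{Step 1: a metric of nonnegative curvature.} On a ball of small radius $2r_0$ in $M_i$ converging to $B_{2r_0}(q)$, solve $\Delta\eta_i=5$ with zero boundary values. Laplacian comparison and the Cheng--Yau estimate give $|\eta_i|\le Cr_0^2$, and $|\nabla\eta_i|\le Cr_0\le1$ on the ball of half the radius. The limit $\eta$ satisfies
$$\Delta_X\eta=5-\langle\nabla\log\rho,\nabla\eta\rangle\ge3-\tfrac18|\nabla\log\rho|^2.$$
Put $\Theta=\psi+\frac12\log\rho-\eta$. By (\ref{eq:gauss}), the curvature measure $\mu=-\Delta_0\Theta$ of $\rho e^{-2\eta}g_X$ satisfies
\begin{equation}\label{eq:mu}
\mu\ge\tfrac18|\nabla\log\rho|_0^2+\tfrac14|\dd\tau|_{\mathbb H,0}^2.
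\end{equation}
In addition it has an atom of mass at least $\pi$ at each orbifold point.

\emph{Step 2: finite total curvature.} Take a tangent cone $Y$ along $t_j$. If $\dim Y=2$, it has no axis by (E). So in either dimension $\n_Y$ acts freely except over isolated points of $Y^*$. Smooth $r$ at scale $t_j$, so that it converges smoothly on the local covers, and choose a regular level of the limit which avoids these points. The corresponding level curves in $X$ have length $O(t_j)$, and along them the geodesic curvature and $|\nabla\log\rho|$ are $O(1/t_j)$.

The connected regions between a fixed circle and these curves exhaust the cylinder and have Euler characteristic at most $1$. The Gauss--Bonnet formula shows that $\mu$ has finite mass. So there are no orbifold points for large $s$, and $\log\rho$ and $\tau$ have finite Dirichlet energy.

\emph{Step 3: the angle is positive.} The mean $\bar\Theta(s)$ over $\varphi$ is concave, and $\bar\Theta'$ has a finite limit $-\beta$. Since $\nu$ is finite near $q$, we have $\int e^{2\Theta}\dd s\,\dd\varphi<\infty$. Jensen's inequality then gives $\beta>0$. It also follows that $\|\Theta\|_{L^1(P_s)}=O(s)$. Hence $\Theta-\bar\Theta$ has no exponentially growing harmonic part. Up to a negligible term, it is the convolution of $\mu$ with the Green function of the cylinder on nonzero Fourier modes. As $\mu(P_s)\to0$, the Brezis--Merle inequality \cite{BrezisMerle} gives
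$$\|e^{\Theta}\|_{L^p(P_s)}=e^{-\beta s+o(s)}\qquad\text{for each }p<\infty.$$
By (\ref{eq:mu}) and Trudinger's inequality, $G^{\pm1}$ and $\rho^{\pm1}$ have norm $e^{o(s)}$ in $L^p(P_s)$, where for $G$ we fix a branch. Since $\rho G_{ab}F^b$ is constant, $e^{2\psi}$ and $e^{2\psi}|F|^2$ are negligible in $L^p$.

\emph{Step 4: the limit of $\rho$.} By (\ref{eq:rho}), $\Delta_0\rho$ is negligible in $L^p$, and $\rho$ grows subexponentially. Thus $\rho=\rho_0+\rho_1s$ up to a term negligible in $W^{2,p}$. The constants are not both zero, because $\rho^{-1}$ also grows subexponentially. In particular $|\nabla\log\rho|_0\to0$. By (\ref{eq:tension}) and small energy regularity for maps of surfaces \cite{SacksUhlenbeck}, $|\dd\tau|_{\mathbb H,0}\to0$ uniformly. Then $\mu\to0$ in $L^p(P_s)$, and so
$$(\psi_s,\psi_\varphi)\to(-\beta,0)$$
uniformly. Elliptic regularity now bounds all derivatives of $\psi$, $\log\rho$ and $\tau$, the last in the hyperbolic metric. So the negligible terms above are negligible with all their derivatives.

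With $\ell=\log\rho$, one component of the trace-free part of (\ref{eq:horizontal}) reads
$$\ell_{ss}-\ell_{\varphi\varphi}-2(\psi_s\ell_s-\psi_\varphi\ell_\varphi)+\tfrac12(\ell_s^2-\ell_\varphi^2)=\tfrac12\big(|\tau_\varphi|_{\mathbb H}^2-|\tau_s|_{\mathbb H}^2\big).$$
If $\rho_1\ne0$, the left side is asymptotic to $2\beta/s$, which contradicts the finite energy of $\tau$. Hence $\rho_1=0$ and $\rho_0>0$. By (\ref{eq:horizontal}) again,
\begin{equation}\label{eq:conformal}
|\tau_s|_{\mathbb H}^2-|\tau_\varphi|_{\mathbb H}^2\quad\text{and}\quad\langle\tau_s,\tau_\varphi\rangle_{\mathbb H}\quad\text{are negligible.}
\end{equation}

\emph{Step 5: the limit of $\tau$.} The monodromy moves points of $\mathbb H$ by arbitrarily small distances and has integer trace. So it has order $1,2,3,4$ or $6$, or it is parabolic. Pass to the 12-fold cover and choose the basis of $\n$ so that $\tau-a\varphi$ is periodic. Here $a\in\R$, and $a=0$ exactly when the order is finite. Write $y=\operatorname{Im}\tau=e^{o(s)}$.

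By (\ref{eq:tension}), $\Delta_0\tau+i(\tau_s^2+\tau_\varphi^2)/y$ is negligible. Differentiating in $\varphi$, we find that $\xi=\tau_\varphi-a$ satisfies
$$|\Delta_0\xi|\le o(1)(|\xi|+|\nabla\xi|_0)+Ce^{-\sigma s}.$$
The function $\xi$ has mean zero on each circle. By the Poincar\'e inequality, $I(s)=\int|\xi|^2\dd\varphi$ satisfies $I''\ge cI-Ce^{-2\sigma s}$ for large $s$. As $I$ grows subexponentially, it decays exponentially, and so $\xi$ is negligible.

If $a=0$, then $|\tau_s|_{\mathbb H}$ is negligible by (\ref{eq:conformal}), and $\tau$ converges exponentially to a point of $\mathbb H$. If $a\ne0$, then (\ref{eq:conformal}) and $y>0$ show that $\tau_s-i|a|$ is negligible. So in both cases $\tau=\tau_0+a\varphi+i|a|s$ up to a negligible term.

Finally, (\ref{eq:gauss}) shows that $\Delta_0(\psi-\frac12\log y)$ is negligible. So $\psi-\frac12\log y+\beta s$ converges exponentially to a constant. Taking $z=e^{-s\pm i\varphi}$ gives the expansions of Definition \ref{def:kodaira}. The tangent cone is the flat cone of angle $2\pi\beta$, or the sector of angle $\pi\beta$ if there are mirrors. Its geodesics do not branch, so $\beta\le1$.
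\end{proof}

\subsection{One-dimensional limits}

If $d=1$, then $X$ is an interval, a half line, a line or a circle, and $\rho^{1/3}$ is semiconcave \cite{KitabeppuLakzian}. So $\rho$ is locally bounded, and it is continuous and positive at interior points. There $m=1$.

\begin{proposition}\label{prop:dim1}
If $d=1$ and $q$ is an endpoint, then $\rho$ is asymptotic to a positive multiple of $1$, $r^{1/3}$ or $r$ at $q$.
\end{proposition}

\begin{proof}
The local covers have metric $\dd r^2+g_r$, where $g_r$ is left invariant on $\R^3$ or on the Heisenberg group. Its Ricci eigenvalues are $-n^2/2$, $-n^2/2$ and $n^2/2$, where $n(r)\ge0$ is the structure constant in an orthonormal frame. The shape operator $k$ satisfies $\tr k=\rho'/\rho$ and $(\rho k)'=\rho(\Ric_{g_r}-\Lambda)$. Hence
\begin{equation}\label{eq:ode}
\rho''=-\rho\,(n^2/2+3\Lambda)\le9\rho.
\end{equation}
So $\rho(0)$ exists, and we may assume that it is zero. Then $\rho'(0)$ exists in $[0,\infty]$. It is not zero, since otherwise (\ref{eq:ode}) would force $\rho\equiv0$. If it is finite, we are done.

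Suppose that $\rho'(0)=\infty$. Then $n>0$, and by the Codazzi equation the center of the Lie algebra is an eigenspace of $k$. Call the eigenvalue $k_3$. The function $P=\rho'+\rho k_3$ satisfies $P'=-4\Lambda\rho$, so it is bounded. From $n'/n=2k_3-\rho'/\rho$ we get
$$(\log n\rho^3)'=2P/\rho=o(\rho'/\rho).$$
Thus $n=\rho^{-3+o(1)}$. Multiplying (\ref{eq:ode}) by $\rho'$ and integrating gives $\rho'=\rho^{-2+o(1)}$. So $\int_0\dd r/\rho$ is finite, and $n\rho^3$ tends to a constant $c>0$. Integrating (\ref{eq:ode}) once more gives $\rho^2\rho'\to c/2$, that is, $\rho^3\sim3cr/2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
The case $d=4$ is the orbifold theorem of \cite{Anderson} \cite{BKN} \cite{Tian}, and the case $d=1$ has just been treated. Theorem \ref{main2} follows from Theorems \ref{thm:dim3}, \ref{thm:axis} and \ref{thm:kodaira}.

At a point of $X^*$ or a removable point, the tangent cone is the normal space of the orbit divided by the isotropy group. It carries the image of Lebesgue measure, and $m$ is the codimension of the orbit. By (C) and Theorems \ref{thm:dim3} and \ref{thm:axis}, these cones are in the list. At a Kodaira point, the expansions give the cone or sector with its area measure, and $m=2$.
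\end{proof}

\section{Global rigidity}

In this section we apply maximum principles across the singular points to prove Main Theorem 3. We then derive the corollary on bubbles.

\subsection{Flat and semi-flat limits}

\begin{proof}[Proof of Theorem \ref{main3}]
(1) By Theorem \ref{thm:dim3}, Lemma \ref{lem:identity} holds on all of $X$. Suppose first that $X$ is compact, which is automatic if $\Lambda>0$. Since $\cL_\pm f_\pm^2=2\lambda|w_\pm|^2$, the strong maximum principle gives $w_\pm=0$. So the local covers are flat and $\Lambda=0$. By (\ref{eq:loglambda}), $\lambda$ is constant and $J=0$. Hence $Z_\pm=0$, the field $K$ is parallel, and $X$ is flat.

Now let $X$ be noncompact with $\Lambda=0$. By (A), the estimates (\ref{eq:area}) and (\ref{eq:fluxbound}) hold for large $t$, so $v$ is bounded. Take $\Xi$ as in (\ref{eq:Xi}), integrate its divergence against $1-\chi_t$, and let $L\to0$. The field $J$ is smooth and divergence free on $X$, so its flux vanishes. For any real constant $a$ we therefore have
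\begin{multline*}
\int(1-\chi_t)(Q_++Q_-)\,\dd\nu\\
\le\int\Big(\lambda^{-1}(|\nabla A_+|+|\nabla A_-|)+|f_+-f_--a|\,|J|\Big)|\nabla\chi_t|\,\dd\nu.
\end{multline*}
With $a=0$ the right side is at most $Cv(t)$. So $Q_\pm$ is integrable, and it vanishes if $\liminf v=0$. Otherwise, rescale along $t_j\to\infty$ as in Proposition \ref{prop:bounded}. The limit is three-dimensional and has $Q_\pm=0$, so $A_\pm$ is parallel on it. With suitable constants $a=a_j$, the right side tends to zero. In either case $Q_\pm=0$ on $X$, and the local covers are flat.

(2) By Theorems \ref{thm:axis} and \ref{thm:kodaira}, $\rho$ is continuous on $X$ and vanishes exactly on the closure of the axes. Elsewhere on $X^*$ it is subharmonic by (\ref{eq:rho}), after reflection across the mirrors. Being bounded, it is also subharmonic across the Kodaira points, which are conformal punctures. It attains a positive maximum, so it is constant. Hence there are no axes, and (\ref{eq:rho}) gives $F=0$ and $\Lambda=0$.

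Now $\tau$ is harmonic by (\ref{eq:tension}), and $\tau^*g_{\mathbb H}=2\kappa g_X$ by (\ref{eq:horizontal}). A weakly conformal harmonic map between surfaces is holomorphic for one of the two local orientations. Then $\kappa=-\frac12\Delta_X\log\operatorname{Im}\tau$, so $g_X/\operatorname{Im}\tau$ is flat. Thus locally $g_X=\operatorname{Im}\tau\,|\dd\zeta|^2$, and the local covers are semi-flat.
\end{proof}

\subsection{Bubbles over a three-dimensional limit}

\begin{proof}[Proof of Corollary \ref{cor:bubbles}]
Consider the compact set of all pointed limits of $(M_i,s_i^{-2}g_i,x_i)$, along subsequences with $s_i\to0$, which have dimension at most three. They are Einstein limits with $\Lambda=0$. By Theorem \ref{main3} and O'Neill's formula, the three-dimensional ones are orbifolds of nonnegative sectional curvature. Dimension cannot increase in a limit, as in (E). So $V=\cH^3(B_1)/(4\pi/3)$ is a continuous function on this set \cite{BGP}. Extend it continuously to all pointed spaces, and let $V_i(s)$ be its value on $(M_i,s^{-2}g_i,x_i)$.

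Let $\R^3/\Gamma$ be the tangent cone at $q$, and suppose that the given limit $Y$ has dimension at most three. We claim that $V(Y)\ge1/|\Gamma|$. If not, choose an irrational number $a$ with $V(Y)<a<1/|\Gamma|$. Along scales tending to zero slowly enough, $V_i$ tends to $1/|\Gamma|$. So there are $s_i\ge t_i$ with $s_i\to0$ and $V_i(s_i)\le a\le V_i(2s_i)$. By Bishop--Gromov in $M_i$, the limit at scale $s_i$ is collapsed. Its three-dimensional volume ratio is at most $a$ at radius $1$ and at least $a$ at radius $2$. It has nonnegative curvature, so the ratio equals $a$ at all radii up to $2$. Then $a$ is the reciprocal of the order of an orbifold group, a contradiction.

The claim also applies to the rescalings of $Y$. So $Y$ is three-dimensional with cubic volume growth. Its local covers are flat, so $\nabla K$ is parallel. If $\nabla K\ne0$, then on an asymptotic cone of $Y$ we get a nonzero Killing field with $u\le Cr$. This contradicts Theorem \ref{thm:dim3}. Hence $K$ is parallel, and $Y$ is a complete flat orbifold with cubic volume growth, that is, a finite quotient of $\R^3$.

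If $Y$ has dimension four, it is a Ricci-flat orbifold of finite energy, and its asymptotic cones are again limits of rescalings of the $M_i$. If one of them has dimension four, $Y$ is ALE by \cite{BKN}. Otherwise they are finite quotients of $\R^3$, by the case just proved.
\end{proof}

\end{document}
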